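\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand\fk[1]{{\mathfrak #1}}
\newcommand\C[1]{{\mathcal #1}}
\newcommand\wh{\widehat}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Lift{\operatorname{Lift}}
\newcommand\Fr{\operatorname{Fr}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{subsection}
\renewcommand\thesection{\Roman{section}}

\begin{document}

\title[Limits of discrete series]
{\bf Limits of discrete series in the cuspidal spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
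\maketitle

\begin{abstract}
We prove that every limit of discrete series of a connected linear
semisimple Lie group, degenerate or not, occurs in
$L^2(\Gamma\backslash G)$ for some cocompact lattice $\Gamma$. In types
$A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$, $G_2$, every arithmetic lattice
has a subgroup of finite index whose cuspidal spectrum contains all of
them. These representations come from a case of functoriality: under local
conditions, Hecke's lifting of characters of a quadratic extension extends
to simply connected groups of every type, with control of the archimedean
components. The tools are the trace of an automorphism of finite order and a
congruence modulo $2$ in the stable trace formula.
\end{abstract}

\section*{\bf Outline}
\begin{description}
\item[I] Introduction
\item[II] Assumptions and Notation
\item[III] Endoscopic groups
\item[IV] Characters of tori
\item[V] Transfer in the archimedean case
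\item[VI] Test functions in the $p$-adic case
\item[VII] The trace formula
\item[VIII] A congruence for the stable trace
\item[IX] The main theorems
\end{description}

\section{\bf Introduction}

The Riemann--Roch theorem counts holomorphic cusp forms of weight
$k\ge2$. In weight one it gives no information, and the first examples had
to be constructed by Hecke from characters of quadratic fields. Forms of
weight $k\ge2$ generate discrete series representations of
$SL(2,\mathbb R)$, while forms of weight one generate limits of discrete
series.

The same contrast appears for any semisimple Lie group $G_0$ with a compact
Cartan subgroup. Each discrete series representation occurs in the cuspidal
spectrum of a suitable arithmetic lattice, by DeGeorge--Wallach \cite{DW}
and Clozel \cite{Cl}, and the reason is that it has positive Plancherel
measure. A limit of discrete series has Plancherel measure zero, so this
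reasoning does not apply. Index theory \cite{Mo} only computes alternating
sums of multiplicities. A limit is called \emph{degenerate} if its parameter
is orthogonal to a compact root. The character of such a representation
vanishes on the compact Cartan subgroup, so it does not contribute to these
sums at all.

Whether a given limit occurs in $L^2(\Gamma\backslash G_0)$ is nevertheless
of arithmetic interest. Automorphic representations attached to Galois
representations with finite image have infinitesimal character zero, and
this led Carayol \cite{Ca} and Carayol--Knapp \cite{CK} to study the most
degenerate limits. For classical groups examples can be obtained from theta
series or from the endoscopic classification. Neither method treats a
general group (see \ref{history}).

\subsection{}\label{intro1}
Our goal is to settle this existence problem. Let $E/F$ be a quadratic
extension of number fields, and $G$ a simply connected semisimple group over
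$F$. Write $w_0$ for the longest element of the Weyl group. We consider the
following hypothesis.
\begin{itemize}
\item[(H)] The Galois group acts on the based root datum of $G$ through
$\Gal(E/F)$, the nontrivial element acting by $-w_0$. The group $G$ is
quasisplit at every finite place which splits in $E$.
\end{itemize}
If $G$ has type $A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$, this can
always be arranged by the choice of $E$.

\begin{theorem}[theorem \ref{main2}]
Assume (H), with $F$ totally real and $E$ totally imaginary. There is a
compact open subgroup $K_f\subset G(\bA_f)$ such that every discrete series
representation and every limit of discrete series of $G(F_\infty)$ occurs in
$L^2_{cusp}(G(F)\backslash G(\bA)/K_f)$.
\end{theorem}

\begin{corollary}[corollary \ref{lattices}]
A connected linear semisimple Lie group with a compact Cartan subgroup has a
cocompact lattice $\Gamma$ such that $L^2(\Gamma\backslash G_0)$ contains
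all its limits of discrete series.
\end{corollary}

\subsection{}
Let $X$ be the coroot lattice of $G$, let $U$ be the norm one torus of
$E/F$, and put $T=X\otimes U$. An automorphic character $\chi$ of $T$
defines a Langlands parameter $\phi_\chi$ for $G$. For $G=SL(2)$ these are
the parameters of the forms of Hecke and Maass. The previous theorem is a
consequence of the next one, in which $E/F$ is arbitrary.

\begin{theorem}[theorem \ref{main1}]
Assume (H), and let $\chi$ satisfy the local conditions (A) and (B) of
\ref{conditions}. Then every member of the archimedean $L$-packet of
$\phi_\chi$ is the infinite component of a cuspidal representation of
$G(\bA)$ whose Satake parameters are those of $\phi_\chi$.
\end{theorem}

The conditions say that $\chi$ is in general position at a few places which
do not split in $E$. When $G$ is quasisplit, two places suffice.

\subsection{}
One step of our argument resembles an idea of Barbasch and Speh \cite{BS}, who build on
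\cite{BLS}. To show that a space of cusp forms is nonzero, they compute the
trace of an automorphism of finite order on it. They use a simple trace
formula, and concentrate the test function near the automorphism so that the
geometric side can be controlled.

We do something similar with an inner automorphism, given by a regular element
$\gamma\in T(F_v)$. In \cite{BS} the test function at infinity is a
Lefschetz function, and the geometric side can then be evaluated. Lefschetz
functions do not see limits of discrete series, so we leave the function at
infinity arbitrary. In place of an evaluation we use the fact that the trace
of an automorphism of finite order is an algebraic integer.

The stable part of the trace formula is the full trace minus the endoscopic
terms, and these are stable traces for smaller groups. Iterating leads down
to $T$, which contributes with denominator $2^n$, where $n$ is the rank. All
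other groups contribute with smaller denominators. We know nothing about
their automorphic spectra, but after multiplication by $2^n$ they disappear
modulo $2$ (theorem \ref{congruence}).

\subsection{}
Sections \ref{notation} and \ref{endo} fix the notation and the groups which
occur in the induction. Section \ref{tori} proves a rigidity property of
$\phi_\chi$. Sections \ref{real} and \ref{padic} contain the local analysis.
The main point there is to find test functions whose traces are integral and
whose transfers are of the same kind. Section \ref{trace} sets up the trace
formula, section \ref{cong} proves the congruence, and section \ref{mains}
draws the conclusions.

\section{\bf Assumptions and Notation}\label{notation}

\subsection{}\label{not1}
From now on $G$ satisfies (H), and $G^*$ is its quasisplit inner form. We
write $\Gamma_F$ and $W_F$ for the Galois and Weil groups, $C_E$ for the
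idele class group of $E$, $W$ for the Weyl group, and $n$ for the rank of
$X$. The dual group $\wh G$ is adjoint, with maximal torus
$\wh T=\Hom(X,\bC^\times)$. Put
\[
A=\{s\in\wh T: s^2=1\},\qquad |A|=2^n .
\]
Every coroot belongs to a basis of $X$, so it is nontrivial on $A$.
Therefore
\begin{equation}\label{centA}
\operatorname{Cent}_{\wh G}(A)^0=\wh T .
\end{equation}

Let $\C T\subset{}^LG=\wh G\rtimes W_F$ consist of the elements which
normalize $\wh T$ and act on it trivially if they lie over $W_E$, and by
inversion otherwise. The Tits lift of $w_0$ is fixed by $\Gamma_F$. Its
square is $(2\rho)(-1)$, which is $1$ because $\wh G$ is adjoint. This
identifies $\C T$ with ${}^LT$. A unitary character $\chi$ of
$T(F)\backslash T(\bA)$ thus gives a parameter
\[
\phi_\chi:W_F\longrightarrow\C T\subset{}^LG .
\]
Its restriction to $W_E$ is the homomorphism $\eta_\chi:C_E\to\wh T$ with
$\langle\eta_\chi(x),y\rangle=\chi(y\otimes x/\bar x)$ for $y\in X$, and
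this restriction determines $\chi$. For $w\in W$ the parameters
$\phi_{w\chi}$ and $\phi_\chi$ are conjugate under $\wh G$.

\subsection{}
We fix a valuation ring $\C O\subset\bC$ whose maximal ideal $\fk P$
contains $2$. It contains all algebraic integers. Odd primes and their
square roots are units in $\C O$, and roots of unity of $2$-power order are
congruent to $1$ modulo $\fk P$. \emph{The letter $\zeta$ always denotes a
root of unity of $2$-power order.}

Test functions are regarded as measures, so traces do not depend on a Haar
measure. Adelic centralizers carry Tamagawa measures.

\subsection{}\label{conditions}
Let $S$ be a finite set of places. We assume it contains the archimedean
places, the places above $2$, and those where $E$ or $G$ is ramified. Let
$S_0\subset S$ be a nonempty set of finite places which do not split in $E$,
containing all finite places where $G$ is not quasisplit.

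Fix a $W$-invariant inner product on $X\otimes\bQ$. It determines a
nondegenerate invariant form $\langle\ ,\ \rangle$ on $\fk t$ and on each of
the Lie algebras below. For finite $u\in S$, fix a nontrivial additive
character $\psi_u$ of $F_u$. Fix also a $W$-stable lattice
$\Lambda_u\subset\fk t(F_u)$ which $\exp$ maps isomorphically onto an open
subgroup of $T(F_u)$. For any $\chi$ there is $Y_u\in\fk t(F_u)$ with
\begin{equation}\label{slope}
\chi_u(\exp Z)=\psi_u(\langle Y_u,Z\rangle),\qquad Z\in\Lambda_u .
\end{equation}
For $u\in S_0$ fix a nonempty compact set $\Omega_u$ of regular elements of
$\fk t(F_u)$. Let $N$ be a large constant, depending only on the data chosen
so far. The conditions on $\chi$ are as follows.
\begin{itemize}
\item[(A)] For $u\in S_0$ one can take $Y_u\in a_u^2\Omega_u$, with
$a_u\in F_u$ and $|a_u|\ge N$.
\item[(B)] There is a place $v\notin S$, inert in $E$, such that $\chi$ is
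unramified outside $S\cup\{v\}$, and the odd order parts of the characters
$w\chi_v$ $(w\in W)$ are distinct.
\end{itemize}
Note that $T(F_v)$ is profinite, so $\chi_v$ has finite order. We fix an
embedding $\bar F\subset\bar F_v$. The decomposition group $\Gamma_v$ acts
on $\wh T$ by inversion, with fixed points $A$.

\section{\bf Endoscopic groups}\label{endo}

\subsection{}\label{family}
We define a family of pairs $(M,\C M)$, where $M$ is quasisplit over $F$ and
$\C M\subset{}^LG$ is an extension of $W_F$ by a group
$\wh M\supset\wh T$. The first member is $(G^*,{}^LG)$. If $(M,\C M)$ is a
member, so is each elliptic endoscopic datum $(H,\C H,s)$ of $M$ which is
unramified outside $S$ and satisfies
\[
s\in A,\qquad s\notin Z(\wh M),\qquad
\wh H=\operatorname{Cent}_{\wh M}(s)^0 .
\]
We then write $H\prec M$. Here $s$ is taken modulo
\[
A_M=A\cap Z(\wh M),
\]
but we do \emph{not} identify data which are conjugate under the Weyl group
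$W_M$. The number of roots drops at each step, and $\C H$ is determined by a
homomorphism from $\Gamma_F$ to a finite group, unramified outside $S$. So
the family is finite, and it does not depend on $v$.

\begin{definition}
A member $M$ is \emph{adapted} if $\C M$ contains the part of $\C T$ lying
over $W_{F_v}$. It is \emph{standard} if $\C M\supset\C T$.
\end{definition}

Suppose $M$ is standard. Then each nontrivial $s\in A/A_M$ gives exactly one
standard $H\prec M$, namely $\C H=\wh H\C T$. If $M$ is not standard, no
$H\prec M$ is standard. A standard torus is equal to $T$.

\subsection{}\label{aux}
As usual, each step requires an auxiliary central extension $M_1\to M$ with
simply connected derived group, and an embedding $\C M\to{}^LM_1$
\cite[2.2]{KS}. These determine a unitary automorphic character of the
kernel. We choose them once and for all, unramified outside $S$
\cite[Lemma 7.1]{Ar1}.

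Representations of $M$ will mean representations of $M_1$ with this central
character, and test functions transform by its inverse. Their Langlands
parameters take values in $\C M$. Near the identity of a $p$-adic group the
extension splits and the character is trivial, so it plays no role there.

We fix a pinning of each $M$ over $F$, and use the transfer factors
$\Delta_0$ of \cite[3.7]{LS} attached to it. Their product over all places
is the canonical adelic transfer factor. Outside $S$ the pinning also
defines hyperspecial subgroups, and $\Delta_0$ is the normalization for
which the fundamental lemma holds.

\subsection{}\label{tam}
The Tamagawa number of $M$ is
\[
\tau(M)=|\pi_0(Z(\wh M)^{\Gamma_F})|\cdot|\ker^1(F,Z(\wh M))|^{-1}
\]
by \cite{Ko1,Ko3}.

\begin{lemma}
Let $M$ be adapted. Then $2^n/\tau(M)$ is an integer. It is even unless $M$
is a torus for which $\Gamma_F$ fixes $A$ pointwise. It is $1$ for $M=T$.
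\end{lemma}
\begin{proof}
We have $Z(\wh M)^{\Gamma_F}\subset Z(\wh M)^{\Gamma_v}=A_M$. By
(\ref{centA}), $A_M=A$ only if $M$ is a torus. Finally $\tau(U)=2$.
\end{proof}

\subsection*{Example}
If $G$ has type $E_8$, then $A$ has $255$ nontrivial elements. Of these,
$120$ give groups of type $E_7\times A_1$ and $135$ give groups of type
$D_8$. What will matter is that $255$ is odd.

\section{\bf Characters of tori}\label{tori}

\subsection{}\label{rigid}
Condition (A), with $N$ large, implies that
\begin{equation}\label{order}
w\chi/\chi\ \text{ has order }>2|W|^2\ \text{ for all } w\ne1 .
\end{equation}
The order may be infinite.

\begin{proposition}
Let $M$ be an adapted torus for which $\Gamma_F$ fixes $A$ pointwise. Let
$\phi':W_F\to\C M$ be a bounded parameter such that $\phi'(\Fr_u)$ is
$\wh G$-conjugate to $\phi_\chi(\Fr_u)$ for almost all $u$. Then $M$ is
standard, and $\phi'=\phi_{w\chi}$ up to $\wh T$-conjugacy for some
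$w\in W$.
\end{proposition}
\begin{proof}
We work with the places $\fk p$ of $E$ of degree one over $F$. If a unitary
homomorphism $C_E\to\wh T$ has order $d\le\infty$, then by Hecke's
equidistribution theorem it is trivial at a set of $\fk p$ of density at
most $1/d$. Put $\eta=\eta_\chi$. By (\ref{order}), $\eta(\fk p)$ has
trivial stabilizer in $W$ outside a set of density $<1/2$. At such $\fk p$
its centralizer in $\wh G$ is $\wh T$.

Through $\phi'$ the group $W_E$ acts on $\wh T$ by a homomorphism to $W$.
Suppose this homomorphism is nontrivial. Then $\phi'(\Fr_{\fk p})\notin\wh T$
on a set of density $\ge1/2$. So there is $\fk p$ such that
$g=\phi'(\Fr_{\fk p})$ is not in $\wh T$ and has a torus as centralizer. This
torus contains $A$, so it equals $\wh T$ by (\ref{centA}). It also contains
$g$, a contradiction. Thus $W_E$ acts trivially. Since $M$ is adapted and
$v$ is inert, $\C M=\C T$.

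Write $\phi'=\phi_{\chi'}$ and $\eta'=\eta_{\chi'}$. For almost all $\fk p$
we have $\eta'(\fk p)\in W\eta(\fk p)$. After replacing $\chi$ by a
$W$-conjugate, $\eta'(\fk p)=\eta(\fk p)$ on a set of upper density
$\ge1/|W|$. So $\eta'/\eta$ has order $d\le|W|$.

Suppose $d>1$. Then $\eta'(\fk p)\neq\eta(\fk p)$ on a set of density
$\ge1/2$. At almost every such $\fk p$, one of the homomorphisms
$(w\eta/\eta)^d$ with $w\ne1$ is trivial. Each of these has order $>2|W|$ by
(\ref{order}), so the set has density $<1/2$. This contradiction shows that
$\chi'=\chi$.
\end{proof}

\section{\bf Transfer in the archimedean case}\label{real}

\subsection{}\label{lattice}
Let $\C L(M)$ be the $\C O$-module spanned by the irreducible characters of
$M(F_\infty)$. The characters of the standard modules form another basis of
it. For a parameter $\phi$ of $M(F_\infty)$, let $\Theta^M_\phi$ be the sum
of the standard modules attached to the members of its $L$-packet. If $\phi$
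is bounded, these modules are irreducible and tempered. The stable virtual
characters are the linear combinations of the $\Theta^M_\phi$
\cite{Sh1,ABV}. Since the packets are disjoint, the stable elements of
$\C L(M)$ are the combinations with coefficients in $\C O$.

For $H\prec M$, let $\Lift$ be the map on stable virtual characters dual to
the transfer $f\mapsto f^H$ of $K$-finite test functions \cite{Sh2,CD}.
Shelstad's theorem \cite{Sh2,Sh3}, extended to standard modules by parabolic
induction, states that
\begin{equation}\label{shel}
\Lift\Theta^H_\phi=\zeta\sum_{\pi}\pm I(\pi).
\end{equation}
Here $\pi$ runs over the packet of $\phi$ for $M$, and $I(\pi)$ is its
standard module. The coefficients are signs because archimedean component
groups are elementary abelian $2$-groups. The factor $\zeta$ is the fourth
root of unity which relates $\Delta_0$ to the Whittaker normalization. This
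gives the following.

\begin{lemma}
$\Lift$ maps the stable elements of $\C L(H)$ into $\C L(M)$, and
\[
\Lift\Theta^H_\phi\equiv\Theta^M_\phi\pmod{\fk P\C L(M)}.
\]
\end{lemma}

The same holds for the transfer from $G^*$ to $G$. It sends
$\Theta^{G^*}_\phi$ to $\pm\Theta^G_\phi$, which is zero when the packet for
$G$ is empty \cite{Sh1}.

\subsection{}\label{limits}
Let $u$ be a real place which becomes complex in $E$. Then $T(F_u)$ is
compact, and $\chi_u$ is a weight $\lambda\in\Hom(X,\bZ)$. The group
$G(F_u)$ is connected and has a compact Cartan subgroup. Since
$\rho\in\Hom(X,\bZ)$, the Harish-Chandra parameters of its discrete series
and limits of discrete series all lie in $\Hom(X,\bZ)$.

The packet of $\phi_{\chi,u}$ consists of all discrete series or limits of
discrete series with parameter in $W\lambda$ \cite[4.3]{Sh2}. So every such
representation, degenerate or not, is in the packet of $\phi_{\chi,u}$ for a
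suitable $\chi_u$. When $G(F_u)$ is compact, we count all its irreducible
representations as discrete series.

\section{\bf Test functions in the $p$-adic case}\label{padic}

\subsection{}\label{types}
Let $k=F_u$ with $u\in S$ finite, and let $\psi=\psi_u$. Let $M$ be a
connected reductive group over $k$ whose Lie algebra $\fk m$ carries a
nondegenerate invariant form. Let $p:\fk m\to\fk c$ be the adjoint quotient.
For a test measure $f$ supported near $1$, and regular semisimple
$Y\in\fk m(k)$, put
\[
\wh f(Y)=\int\psi(\langle Y,Z\rangle)f(\exp Z),\qquad
J_Y(f)=\int_{\Ad M(k)Y}\wh f .
\]
The orbit carries the Liouville measure, which is self-dual on
$\fk m/\fk m_Y$ for the bicharacter $\psi(\langle Y,[\ ,\ ]\rangle)$. Thus
$J_Y(f)$ is the usual normalized orbital integral of $\wh f$ for self-dual
Haar measures.

The next construction follows Howe \cite{Ho} and, near the nilpotent cone,
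Rodier \cite{Rod} and M\oe glin--Waldspurger \cite{MW}. For part (3) compare
\cite{BP}.

\begin{lemma}
Let $B\subset\fk c(k)$ be compact and open. Let $\sigma:B\to\fk m(k)$ be an
analytic section of $p$ whose values are regular, but not necessarily
semisimple. For $a\in k$ with $|a|$ large there is a test measure $f$, whose
support shrinks to $1$ as $|a|\to\infty$, with the following properties.
\begin{enumerate}
\item $\tr\pi(f)\in\bZ$ for every admissible representation $\pi$.
\item $J_Y(f)=1$ if $Y$ is $M(k)$-conjugate to an element of $a^2\sigma(B)$,
and $J_Y(f)=0$ otherwise.
\item If $\sigma(B)$ consists of elliptic regular semisimple elements, then
$f$ is a cusp form.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a lattice $L\subset\fk m(k)$ with
$\psi(\langle x,\frac12[L,L]\rangle)=1$ for all $x\in\sigma(B)$. Let
$L^\perp$ be its annihilator under $\psi(\langle\ ,\ \rangle)$.

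For $x\in\sigma(B)$, the bicharacter
$\omega_x=\psi(\langle x,[\ ,\ ]\rangle)$ is nondegenerate on
$\fk m/\fk m_x$. The image of $L$ in this space is contained in its dual
lattice, with some index $d_x^2$. Choose a lattice $L_x\supset L$ which maps
onto the dual lattice. By compactness we can take all the $L_x$ inside one
bounded set. All estimates below are uniform in $x$ for the same reason.

Put $K=\exp(a^{-1}L)$ and $K_x=\exp(a^{-1}L_x)$. On these sets, the terms of
degree $\ge3$ in the Campbell--Hausdorff formula are $O(|a|^{-3})$. So they
are killed by $\psi(a^2\langle x,\cdot\rangle)$ when $|a|$ is large. It
follows that $K$ is a normal subgroup of $K_x$ with quotient $L_x/L$, and
that
\[
\psi_x(\exp Z)=\psi(a^2\langle x,Z\rangle)
\]
is a character of $K$ fixed by $K_x$. The $\psi_x$-eigenspace of $\pi$ is
then a projective representation of $L_x/L$ with commutator pairing
$\omega_x$. The radical of this pairing has index $d_x^2$, so the dimension
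of the eigenspace is divisible by $d_x$. Let $e_x$ be the idempotent
attached to $\psi_x$. We have shown that
\begin{equation}\label{div}
\tr\pi(e_x)\in d_x\bZ .
\end{equation}

The function $\wh e_x$ is the characteristic function of $a^2D_x$, where
$D_x=x+a^{-1}L^\perp$. At regular elements $p$ is a submersion, and the
orbits are open in its fibres. We apply the implicit function theorem, with
$|a|$ large. It shows that
\[
p(D_x)=p(x)+a^{-1}dp_x(L^\perp).
\]
It also shows that the fibre of $p$ in $D_x$ through a point $y$ is
$\Ad(\exp a^{-1}L_y)y$, and that $y$ is conjugate to $\sigma(p(y))$. Here
$L_y$ is defined in the same way as $L_x$, and $d_y=d_x$. For the Liouville
measure at $a^2y$, the image of $a^{-1}L_y$ in $\fk m/\fk m_y$ has volume
$d_y$. Hence $J_Y(e_x)=d_x$ if $Y$ is conjugate to an element of
$a^2\sigma(p(D_x))$, and $J_Y(e_x)=0$ otherwise.

The lattice $dp_x(L^\perp)$ is locally constant in $x$. So for $|a|$ large,
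$B$ is a disjoint union of sets $p(D_{x_i})$. Then
\[
f=\sum_i d_{x_i}^{-1}e_{x_i}
\]
satisfies (2), and it satisfies (1) by (\ref{div}).

For (3), it is enough to see that $\psi_x$ is nontrivial on $K\cap N_Q$ for
every proper parabolic subgroup $Q$ with unipotent radical $N_Q$. If it were
trivial, $D_x$ would meet the Lie algebra of $Q$. This is impossible, since
$D_x$ consists of elliptic regular elements when $|a|$ is large.
\end{proof}

\subsection{}\label{atS}
For each finite $u\in S$ we choose a compact open set $B_u$ in the adjoint
quotient of $\fk g$ over $F_u$.
\begin{itemize}
\item If $u\in S_0$, then $B_u$ contains the image of $\Omega_u$ and lies in
the image of the regular set of $\fk t(F_u)$. The element $a_u$ is the one
in (A).
\item If $u\notin S_0$, then $B_u$ is a neighborhood of $0$. We take $|a_u|$
large, and so large that $a_u^{-2}Y_u$ maps into $B_u$.
\end{itemize}
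For $M$ in the family, pull $B_u$ back to the adjoint quotient of $\fk m$.
Apply lemma \ref{types} to this set, to the Kostant section attached to the
pinning, and to $a=a_u$. Call the result $f^M_u$. It is a cusp form if
$u\in S_0$. Since the family is finite, one constant $N$ serves for all $M$.

\begin{proposition}
If $H\prec M$, then $\zeta f^H_u$ is a transfer of $f^M_u$ for some $\zeta$.
For $M=T$, each character $w\chi_u$ has trace $1$ on $f_u^T$.
\end{proposition}
\begin{proof}
The transfer factor $\Delta_0$ for Lie algebras equals $1$ on the Kostant
section \cite{Ko4}, and it is invariant under scaling by squares. A regular
stable class contains exactly one rational class which meets $a_u^2$ times
the Kostant section. So by part (2) of lemma \ref{types}, $\wh f^H_u$ is a
transfer of $\wh f^M_u$.

By Waldspurger's theorem \cite{Wa1}, now unconditional \cite{Wa2,Ngo},
transfer commutes with the Fourier transform up to a quotient of Weil
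indices. This quotient is an eighth root of unity. Near the identity, $\exp$
identifies the transfer factors for the groups with those for the Lie
algebras. This proves the first claim.

By (\ref{slope}), the trace of $w\chi_u$ on $f_u^T$ is $\wh f^T_u(wY_u)$.
This is $1$ because $a_u^{-2}wY_u$ maps into $B_u$.
\end{proof}

For $M=T$ with its auxiliary extension, the representation with parameter
$\phi_{w\chi}$ is $w\chi$ times a fixed character which is unramified
outside $S$. We take the $|a_u|$ large enough for this character to be
trivial on the supports.

\subsection{}\label{atv}
We now turn to the place $v$. By (B), the characters $w\chi_v$ remain
distinct modulo $\fk P$. They are therefore linearly independent over
$\C O/\fk P$. Their sum is locally constant, so there is a strongly regular
$\gamma\in T(F_v)$ with
\begin{equation}\label{unit}
\beta:=\sum_{w\in W}(w\chi_v)(\gamma)\notin\fk P .
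\end{equation}
Let $T_0\subset T(F_v)$ be a small $W$-stable open pro-$\ell$ subgroup,
where $\ell$ is the residue characteristic of $v$. Recall that $\ell$ is
odd. We require that $\chi_v$ be trivial on $T_0$, that the sets
$w(\gamma T_0)$ be disjoint, and that all Weyl discriminants $|D_M|$ and
transfer factors be constant on $\gamma T_0$.

If $M$ is adapted, fix an embedding of $T$ in $M$ over $F_v$. Let $f^M_v$ be
a test measure supported on the conjugates of $\gamma T_0$, with
\[
|D_M(\delta)|^{1/2}O_\delta(f^M_v)=\vol(T_0)^{-1},\qquad
\delta\in\gamma T_0 .
\]
On the auxiliary extension, $\delta$ is lifted to the maximal compact
subgroup of its torus.

\begin{proposition}
\begin{enumerate}
\item $\tr\pi(f_v^M)\in\C O$ for every irreducible $\pi$.
\item Let $H\prec M$ be adapted. At elements of $\gamma T_0$, the stable
orbital integrals of a transfer of $f_v^M$ agree with those of $f^H_v$, up
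to a fixed sign.
\item For $M=T$, the trace of $w\chi_v$ on $f_v^T$ is $(w\chi_v)(\gamma)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the Weyl integration formula, $\tr\pi(f_v^M)$ is the average of
$|D_M|^{1/2}\Theta_\pi$ over $\gamma T_0$. An element
$\delta\in\gamma T_0$ is compact, so it normalizes arbitrarily small open
subgroups $K$. For $K$ small, $\Theta_\pi(\delta)$ is the trace of $\delta$
on $\pi^K$. Now $\delta$ acts on this space by an automorphism of finite
order, so the trace is an algebraic integer. The factor $|D_M|^{1/2}$ and
the averaging only introduce powers of $\sqrt\ell$. This proves (1).

For (2), use unramified quadratic $\chi$-data in \cite{LS}. The factors
$\Delta_{I}$, $\Delta_{II}$ and $\Delta_{III_1}$ are signs. The factor
$\Delta_{III_2}$ is an unramified character, so it is trivial on compact
elements. The factor $\Delta_{IV}$ is absorbed by the normalization of the
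orbital integrals. Part (3) is clear.
\end{proof}

\subsection{}\label{unram}
Outside $S\cup\{v\}$ we use an arbitrary element $h$ of the spherical Hecke
algebra. We need two facts. If $H$ is unramified at $u$, the image of $h_u$
under the homomorphism defined by $\C H\subset\C M$ is a transfer of $h_u$.
This is the fundamental lemma \cite{Ngo,Wa2}, which by Hales \cite{Ha} holds
for the whole Hecke algebra and in every residue characteristic; see also
\cite[1.1]{LMW}. If $H$ is ramified at $u$, the transfer of $h_u$ is zero
\cite[7.5]{Ko2}.

\section{\bf The trace formula}\label{trace}

\subsection{The geometric side}\label{geom}
Let $M$ be adapted. For $f_\infty$ a $K$-finite test function on
$M(F_\infty)$, put
\[
f=f_\infty\otimes\bigotimes_{u\in S,\ u\nmid\infty}f^M_u\otimes f^M_v
\otimes h .
\]
Write $I^M(f_\infty,h)$ for the trace of $f$ on the cuspidal spectrum. Write
\[
S^M(f_\infty,h)=\sum_\delta SO_\delta(f),
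\]
where $\delta$ runs over the strongly regular stable classes in $M(F)$. We
do not include the factor $\tau(M)$ in $S^M$. Because of $f_v^M$, only
elliptic classes contribute.

\begin{proposition}
There are $\zeta_H$ such that
\begin{equation}\label{stab}
S^M(f_\infty,h)=\frac{1}{\tau(M)}I^M(f_\infty,h)
-\sum_{\substack{H\prec M\\ \text{adapted}}}\zeta_H\,S^H(f_\infty^H,h^H).
\end{equation}
\end{proposition}
\begin{proof}
The function $f$ is a cusp form at the places of $S_0$, and has regular
elliptic support at $v$. So the simple trace formula of Deligne and Kazhdan
\cite{DKV} applies, and $I^M$ is a sum of regular elliptic orbital
integrals. Grouping them by stable classes gives \cite{La,Ko2,KS}
\begin{equation}\label{prestab}
I^M(f_\infty,h)=\tau(M)\sum_\delta\ \sum_{\kappa\in\fk K(T_\delta/F)}
O^\kappa_\delta(f).
\end{equation}
Here $T_\delta$ is the centralizer of $\delta$. The group
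$\fk K(T_\delta/F)$ consists of the elements of
$(\wh T_\delta/Z(\wh M))^{\Gamma_F}$ whose class in $H^1(F,Z(\wh M))$ is
locally trivial.

Suppose that the term of $(\delta,\kappa)$ is nonzero. Then $\delta$ is
stably conjugate over $F_v$ to exactly one element of $\gamma T_0$. This
gives a distinguished isomorphism $T_\delta\cong T$ over $F_v$, and
identifies $\wh T_\delta$ with $\wh T$. Local triviality at $v$ shows that
$\kappa\in A/A_M$.

The terms with $\kappa=1$ add up to $\tau(M)S^M$. For $\kappa\ne1$, the
element $\kappa$ and the Galois action on $\wh T_\delta$ define an elliptic
endoscopic datum $(H,\C H,\kappa)$. It is adapted, hence unramified at $v$.
It is unramified at the other places outside $S$ by \ref{unram}. So
$H\prec M$. We also obtain a stable class $\delta_H$ in $H(F)$ which meets
$\gamma T_0$ at $v$.

Conversely, every such pair $(H,\delta_H)$ comes from exactly one pair
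$(\delta,\kappa)$. No group of outer automorphisms intervenes, because the
isomorphism $T_\delta\cong T$ has been fixed. The product formula for
transfer factors, together with \ref{atS}, \ref{atv} and \ref{unram}, shows
that $O^\kappa_\delta(f)$ is $\zeta_H$ times the term of $\delta_H$ in
$S^H(f_\infty^H,h^H)$.
\end{proof}

\subsection{The spectral side}\label{spec}
Decompose the cuspidal spectrum according to the infinitesimal character
$\nu$, and the family $c$ of Satake parameters outside $S\cup\{v\}$. This
gives an absolutely convergent expansion
\begin{equation}\label{exp}
I^M(f_\infty,h)=\sum_{\nu,c}\wh h(c)\,I^M_{\nu,c}(f_\infty).
\end{equation}
Each $I^M_{\nu,c}$ is a virtual character of $M(F_\infty)$. For given $\nu$
only finitely many $c$ occur, because the level is fixed. By lemma
\ref{types}(1) and proposition \ref{atv}(1),
\begin{equation}\label{integral}
I^M_{\nu,c}\in\C L(M).
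\end{equation}

By (\ref{stab}) and induction, $S^M$ has an expansion of the form
(\ref{exp}) as well. The terms of such an expansion are unique. This is the
standard separation of infinitesimal characters by multipliers; see
\cite[Ch.~2, \S15]{AC} and \cite[3.3]{Ar2}. Multipliers preserve the
functions whose stable orbital integrals vanish, so each $S^M_{\nu,c}$ is
stable.

Let $[I^M]$ and $[S^M]$ be the sums of the terms for which the image of
$(\nu,c)$ in ${}^LG$ is the pair attached to $\phi_\chi$. These sums are
finite. Formula (\ref{stab}) becomes an identity of virtual characters:
\begin{equation}\label{rec}
[S^M]=\frac1{\tau(M)}[I^M]
-\sum_{\substack{H\prec M\\ \text{adapted}}}\zeta_H\Lift[S^H].
\end{equation}

\section{\bf A congruence for the stable trace}\label{cong}

\subsection{}\label{congruence}
If $M$ is standard, each $\phi_{w\chi}$ takes values in $\C M$. Put
\[
\Xi^M=\sum_{w\in W}(w\chi_v)(\gamma)\,\Theta^M_{\phi_{w\chi,\infty}} .
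\]
If $M$ is not standard, put $\Xi^M=0$.

\begin{theorem}
For every adapted $M$ we have $2^n[S^M]\in\C L(M)$, and
\[
2^n[S^M]\equiv\Xi^M\pmod{\fk P\C L(M)} .
\]
\end{theorem}
\begin{proof}
We use induction on the number of roots.

Suppose first that $M$ is a torus. Then $2^n[S^M]=(2^n/\tau(M))[I^M]$. If
$\Gamma_F$ does not fix $A$ pointwise, then $M$ is not standard, and the
claim follows from lemma \ref{tam} and (\ref{integral}). If $\Gamma_F$ does
fix $A$, we apply proposition \ref{rigid}. When $M$ is not standard, it
shows that $[I^M]=0$. When $M=T$, it shows that the characters in $[I^T]$
are exactly the $w\chi$. These are distinct, and each has multiplicity one.
Their traces at the finite places were computed in \ref{atS} and \ref{atv},
and they give $[I^T]=\Xi^T$. Since $\tau(T)=2^n$, the claim follows.

Now suppose $M$ is not a torus, and multiply (\ref{rec}) by $2^n$. The first
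term on the right lies in $2\C L(M)$, by lemma \ref{tam} and
(\ref{integral}). The induction hypothesis and lemma \ref{lattice} show that
the other terms lie in $\C L(M)$, and that
\[
2^n[S^M]\equiv\sum_{\substack{H\prec M\\ \text{standard}}}\Lift\Xi^H
\equiv\#\{H\prec M\ \text{standard}\}\cdot\Xi^M .
\]
If $M$ is not standard, there are no such $H$. If $M$ is standard, there are
$|A/A_M|-1$ of them by \ref{family}. The group $A/A_M$ is a nontrivial
$2$-group by (\ref{centA}), so this number is odd.
\end{proof}

\subsection*{Example}
For $G=SL(2)$ there is a single step, and (\ref{rec}) expresses the
stabilization of Labesse and Langlands \cite{LL}. The trace $[I^G]$ is
integral, and the term of $T$ has denominator $2$. So the stable part has
denominator $2$, and in particular it is not zero.

\section{\bf The main theorems}\label{mains}

\subsection{}\label{main1}
\begin{theorem}
Assume (H), and let $\chi$ satisfy (A) and (B). Let $\pi_\infty$ be any
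member of the $L$-packet of $\phi_{\chi,\infty}$ for $G(F_\infty)$. Then
$\pi_\infty$ is the infinite component of a cuspidal automorphic
representation $\pi$ of $G(\bA)$. This representation is unramified at every
$u\notin S\cup\{v\}$, with Satake parameter $\phi_\chi(\Fr_u)$.
\end{theorem}
\begin{proof}
We choose a test function on $G(\bA)$. At the finite places outside
$S_0\cup\{v\}$, we identify $G$ with $G^*$ and use the same functions as
before.

Let $u\in S_0$. The torus $T$ is anisotropic over $F_u$, so it embeds in $G$
over $F_u$. Apply lemma \ref{types} to $G$, to $B_u$ and $a_u$, and to a
section with values in $\fk t(F_u)$. The result is a cusp form. As in
\ref{atS}, its stable orbital integrals agree with those of $f_u^{G^*}$ up
to a nonzero constant.

At $v$ we take a function with regular elliptic support and the same stable
orbital integrals as $f_v^{G^*}$. We choose it so that its orbital integrals
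are constant on each stable class.

Now apply (\ref{prestab}) to $G$. The group $\fk K(T_\delta/F)$ embeds in
$A$, which is dual to $H^1(F_v,T)$. Since $H^1(F_v,G)=1$, the latter group
parametrizes the rational classes in the stable class of $\delta$ at $v$. By
the choice at $v$, all terms with $\kappa\ne1$ vanish. So $I^G$ is a nonzero
constant times $S^{G^*}$, evaluated on the transfer of $f_\infty$.

Separating $\nu$ and $c$ as in \ref{spec}, we find that $[I^G]$ is a nonzero
multiple of the transfer of $2^n[S^{G^*}]$ to $G(F_\infty)$. The parameters
$\phi_{w\chi}$ are all conjugate in ${}^LG$. By theorem \ref{congruence} and
\ref{lattice}, this transfer is therefore congruent to
\[
\beta\cdot\Theta^G_{\phi_{\chi,\infty}}\pmod{\fk P\C L(G)}.
\]
The parameter is bounded, so $\Theta^G_{\phi_{\chi,\infty}}$ is the sum of
the irreducible characters in the packet. By (\ref{unit}), $\beta$ is a unit.
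Hence the coefficient of $\pi_\infty$ in $[I^G]$ is not zero.
\end{proof}

The proof shows that $\pi$ has a nonzero vector fixed by any compact open
subgroup under which the chosen test function is bi-invariant. The test
function at the places in $S\cup\{v\}$ which are finite depends only on the
restrictions $\chi_u|_{\exp\Lambda_u}$ and on $\chi_v$.

\subsection{}\label{main2}
\begin{theorem}
Assume (H), with $F$ totally real and $E$ totally imaginary. There is a
compact open subgroup $K_f\subset G(\bA_f)$ with the following property. If
each component of $\pi_\infty$ is a discrete series representation or a
limit of discrete series, then $\pi_\infty$ occurs in
$L^2_{cusp}(G(F)\backslash G(\bA)/K_f)$.
\end{theorem}
\begin{proof}
Choose the data of \ref{conditions}, and elements $Y_u\in a_u^2\Omega_u$
with $|a_u|\geq N$ for $u\in S_0$. Choose an inert place $v\notin S$. The
group $T(F_v)$ has an open subgroup isomorphic to $X\otimes\bZ_\ell^d$ with
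$\ell$ odd. So it has a character $\chi_v$ of $\ell$-power order whose
$W$-conjugates are distinct. None of these choices depends on $\pi_\infty$.
By \ref{limits}, there is a character $\chi_\infty$ of $T(F_\infty)$ whose
packet contains $\pi_\infty$.

Let $T(F_u)_c$ be the maximal compact subgroup of $T(F_u)$. The group
\[
Q=T(F_\infty)\times\prod_{u\in S_0}\exp\Lambda_u\times
\prod_{u\notin S_0,\ u\nmid\infty}T(F_u)_c
\]
is compact, so $Q\cap T(F)$ is finite. Since $\exp\Lambda_u$ is torsion
free, this intersection is trivial. Thus every character of $Q$ extends to a
unitary character of $T(F)\backslash T(\bA)$.

Take the character of $Q$ given by $\chi_\infty$, by (\ref{slope}) on $S_0$,
by $\chi_v$ at $v$, and by $1$ elsewhere. An extension $\chi$ satisfies (A)
and (B). Theorem \ref{main1} and the remark after it finish the proof.
\end{proof}

\subsection*{Remark}
Suppose $F=\bQ$ and $G(\mathbb R)$ is quasisplit. Taking $\chi_\infty=1$
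makes $\chi$ of finite order. We obtain cusp forms whose Satake parameters
come from a Galois representation with finite image, and whose infinite
component is any prescribed totally degenerate limit of discrete series.
These are analogues of Hecke's forms of weight one, and they exist for
instance on the split group $E_8$.

\subsection{}\label{lattices}
\begin{corollary}
Let $G_0$ be a connected linear semisimple Lie group with a compact Cartan
subgroup.
\begin{enumerate}
\item There is a cocompact arithmetic lattice $\Gamma\subset G_0$ such that
every limit of discrete series of $G_0$ occurs in
$L^2(\Gamma\backslash G_0)$.
\item Suppose $G_0$ is simple and noncompact, of type $A_1$, $B_n$, $C_n$,
$E_7$, $E_8$, $F_4$ or $G_2$. Then every arithmetic lattice in $G_0$ has a
subgroup $\Gamma$ of finite index such that every limit of discrete series
occurs in $L^2_{cusp}(\Gamma\backslash G_0)$.
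\end{enumerate}
\end{corollary}
\begin{proof}
Pass to a finite cover and treat the factors separately. We may then assume
that $G_0$ is the group of real points of a simply connected, absolutely
simple group, and is not compact.

For (2), the lattice is commensurable with the integral points of a group
$G$ over a totally real field $F$. This group is $G_0$ at one real place and
compact at the others. In the types listed, $w_0=-1$ and the Dynkin diagram
has no automorphisms. So (H) holds for any totally imaginary $E$ in which
the finitely many finite places where $G$ is not quasisplit do not split.

For (1), take $F$ real quadratic and $E$ totally imaginary, and let $G^*$ be
the quasisplit group described in (H). At a real place, both $G_0$ and the
compact form are inner forms of $G^*$. Fix an inert finite place $u$. By
\cite[2.6]{Ko2}, there is an inner form $G$ which is $G_0$ at one real
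place, compact at the other, and quasisplit at all finite places except
possibly $u$. Indeed the decomposition group at $u$ maps onto $\Gal(E/F)$,
so the class at $u$ can be chosen to cancel the global obstruction. This
group is anisotropic and satisfies (H).

In both cases, apply theorem \ref{main2} with the trivial representation at
the compact places. By strong approximation,
\[
G(F)\backslash G(\bA)/K_f=(G(F)\cap K_f)\backslash G(F_\infty).\qedhere
\]
\end{proof}

\subsection{An example}
Let $G_0=Spin(2m,1)$ and $K=Spin(2m)$. The weight $\rho_K=(m-1,\dots,1,0)$
is the parameter of two limits of discrete series. Their lowest $K$-types
are the half spin representations. By Parthasarathy's formula for the square
of the Dirac operator \cite{Pa}, an occurrence of either one in
$L^2(\Gamma\backslash G_0)$ gives a harmonic spinor on
$\Gamma\backslash G_0/K$. Corollary \ref{lattices} therefore implies the
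following.

\begin{corollary}
Every closed arithmetic hyperbolic manifold of even dimension has a finite
spin cover which carries a nonzero harmonic spinor.
\end{corollary}

The index of the Dirac operator is zero on these manifolds. An example in
dimension four was found by Ratcliffe, Ruberman and Tschantz \cite{RRT},
using the equivariant index theorem.

\subsection{}\label{history}
We close with some comments on earlier work and on the scope of the results.

For $SL(2)$ and its inner forms, theorem \ref{main1} is contained in
\cite{LL}, without local conditions. For unitary groups in three variables
it follows from Rogawski's classification \cite{Rog}, and Carayol \cite{Ca}
studied the degenerate limit of $U(2,1)$ from a geometric point of view.
Automorphic induction for $GL(n)$ is due to Arthur and Clozel \cite{AC}. For
quasisplit symplectic and special orthogonal groups, statements of this kind
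can be extracted from Arthur's classification \cite{Ar2}. All of these rely
on a comparison with $GL(n)$. No such comparison is available for a group
like $E_8$, and we know of no earlier result which covers all limits of
discrete series for the exceptional groups. For the related question about
representations with nonzero cohomology, see \cite{MS} and the references
there.

The reduction modulo $2$ in section \ref{cong} is similar in spirit to the
use of Smith theory by Treumann and Venkatesh \cite{TV}. Their automorphism
acts on the group and produces classes in characteristic $p$. Here the
$2$-group $A$ lies in the dual group, and the conclusion is in
characteristic zero.

Hypothesis (H) covers every real group with a compact Cartan subgroup, but
not every arithmetic lattice in such a group. For example, it excludes
unitary groups built from noncommutative division algebras which are
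ramified at a split place, and the outer forms of type $D_{2m}$. We do not
treat those lattices.

\end{document}
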